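\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exam}[thm]{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Hom}{\operatorname{Hom}}

\begin{document}
\title{On the density of Lipschitz stable maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Lipschitz stable maps from a compact $m$-manifold to an
$n$-manifold are dense if and only if $(m,n)$ is a pair of nice dimensions
in Mather's sense. The reason is that the first moduli of the contact
classification become Lipschitz invariants once the singularities are unfolded.
\end{abstract}
\maketitle

\section{Introduction}

The study of a manifold through the singularities of maps rests on the
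fact that a generic map keeps its shape under small perturbations. Whether
this is true depends on the dimensions and on the regularity required of
the changes of coordinates. Let us recall what is known for maps
$f:M\to N$, where $M$ is compact, $m=\dim M$ and $n=\dim N$.

H.~Whitney \cite{Wh} proved that stable maps are dense when $m=n=2$, and
R.~Thom observed that this fails in large dimensions. J.~Mather
\cite{M5,M6} showed that $C^\infty$ stable maps are dense if and only if
$m<\sigma$, where $s=n-m$ and:
\begin{equation}\label{sigma}
\sigma=\begin{cases}
6s+8& s\ge4,\\
6s+9& 0\le s\le3,\\
9& s=-1,\\
8& s=-2,\\
7-s& s\le-3.
\end{cases}
\end{equation}
These are the \emph{nice dimensions}, and the pairs with $m=\sigma$ form
their boundary. A.~du~Plessis and C.~T.~C.~Wall \cite{dPW} proved that
$C^1$ stable maps are dense in exactly the same range. By the Thom--Mather
theorem \cite{GWPL}, topologically stable maps are dense in all dimensions.

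The Lipschitz category lies between the last two results, and the evidence
there points in both directions. By T.~Mostowski \cite{Mo} and
A.~Parusi\'nski \cite{Pa}, semialgebraic sets have no Lipschitz moduli.
M.~A.~S.~Ruas and G.~Valette \cite{RV} proved the same for polynomial germs
under Lipschitz contact equivalence. J.-P.~Henry and A.~Parusi\'nski
\cite{HP} found Lipschitz moduli for functions under right equivalence, but
these do not occur for the quartics and cubics which bound the nice
dimensions (see \cite{NRT}). The work closest to ours is that of
M.~A.~S.~Ruas and S.~Trivedi \cite{RT}. They asked whether Lipschitz
stability is generic, and proved that the unimodal strata on the boundary
of the nice dimensions are trivial for Lipschitz contact equivalence. This
suggested that Lipschitz stable maps might still be dense on the boundary;
see the discussion and the conjectures in \cite{Ru}. The question also
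bears on formulas such as those of N.~Dutertre and T.~Fukui \cite{DF},
which are sums over singularity types and assume that there are finitely
many of them. One could hope to secure this finiteness outside the nice
dimensions by counting Lipschitz types.

In this paper, we answer the question for all $(m,n)$: \emph{Lipschitz
stable maps are dense if and only if $m<\sigma$} (Theorem \ref{Main} and
Corollary \ref{Dense}). In particular, they are not dense at any pair on the
boundary. For $m>\sigma$ we also find an open set of maps each of which has
uncountably many Lipschitz singularity types (Corollary \ref{Types}).

Section \ref{SecBlow} contains the definitions and a lemma on blow-ups.
In Section \ref{SecStrata}, we describe a unimodal stratum for each value
of $s$ and state our local result, Theorem \ref{Rigid}: the modulus is a
Lipschitz invariant of generic unfoldings. We prove it for unfoldings of
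functions in Section \ref{SecFunctions} and for unfoldings of quadratic
maps in Section \ref{SecQuadratic}. In each case a blow-up of the
equivalence preserves so many foliations or incidences that a part of it
must be linear. The use of blow-ups in Lipschitz singularity theory is
borrowed from J.~E.~Sampaio \cite{Sa}, and the idea that a web makes a
homeomorphism rigid appears in J.-P.~Dufour's work on diagrams of maps
\cite{Du}. We end with the global results in Section \ref{SecDensity}.

\setcounter{tocdepth}{2}
\tableofcontents

\section{Blow-ups of Lipschitz maps}\label{SecBlow}

In this section, we fix the terminology and prove an elementary lemma.
Manifolds are smooth, second countable and without boundary, and
$C^\infty(M,N)$ carries the Whitney topology.

\begin{defn}
Two smooth maps, or map-germs, $f$ and $f'$ are \textbf{Lipschitz
equivalent} if $K\circ f=f'\circ H$ for some locally bi-Lipschitz
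homeomorphisms $H$ and $K$. A map is \textbf{Lipschitz stable} if it is
Lipschitz equivalent to every map in one of its neighborhoods.
\end{defn}

We do not require $H$ and $K$ to be close to the identity. The following
example shows the kind of constraint that we will exploit.

\begin{exam}
Consider the fold $f(u,x)=(u,x^2)$ and put
$b(u,y)=1+\varepsilon|y|/\sqrt{u^2+y^2}$. For small $\varepsilon>0$, the map
$K(u,y)=(u,b(u,y)y)$ is bi-Lipschitz and preserves the discriminant. Its
lift $H(u,x)=(u,x\sqrt{b(u,x^2)})$ is not Lipschitz: the points $(0,x)$ and
$(x^2,x)$ have images at a distance of order $|x|$. The trouble is that $K$
does not respect the lines parallel to the discriminant.
\end{exam}

Let $H$ be a map between Euclidean spaces which is Lipschitz near $z$, and
let $r_j\to0^+$. By the Arzel\`a--Ascoli theorem, a subsequence of:
$$
H_j(\zeta)=\frac{H(z+r_j\zeta)-H(z)}{r_j}
$$
converges uniformly on bounded sets. We call the limit $H_*$ a
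\textbf{blow-up} of $H$ at $z$. Blow-ups along the same sequence are
compatible with composition, and the blow-up of a $C^1$ map is its
differential. Hence a blow-up of a bi-Lipschitz homeomorphism between open
sets is a bi-Lipschitz homeomorphism of the whole space. We will write $r$
for $r_j$, and $C$ for positive constants.

\begin{defn}
Let $P,P':V\to W$ be maps between Euclidean spaces. A bi-Lipschitz
homeomorphism $h$ of $V$ \textbf{matches} $P$ with $P'$ if, for all $x_1,x_2$:
$$
C^{-1}|P(x_1)-P(x_2)|\le|P'(h(x_1))-P'(h(x_2))|\le C|P(x_1)-P(x_2)|.
$$
\end{defn}

Let $P$ be a polynomial map of degree at most $2$ with quadratic part $Q$.
If the image of $dP_x$ is a hyperplane $\ker t$, $t\in W^*$, the
\emph{Hessian} of $P$ at $x$ is the restriction of $t\circ Q$ to $\ker dP_x$.

\begin{lem}\label{Rank}
Let $P$ and $P'$ have degree at most $2$, let $h$ match them, and put $x'=h(x)$.
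\begin{enumerate}
\item The ranks of $dP_x$ and $dP'_{x'}$ are equal.
\item If their images are hyperplanes, then the Hessians at $x$ and $x'$
have the same nullity.
\end{enumerate}
\end{lem}
\begin{proof}
Let $h_*$ be a blow-up of $h$ at $x$. Then $|dP'_{x'}(h_*(v))|$ is
comparable to $|dP_x(v)|$. So $h_*$ maps one kernel onto the other, which
gives (1).

Let $q$ and $q'$ be the Hessians, defined by unit covectors $t$ and $t'$.
For $v_1,v_2\in\ker dP_x$, choose $v$ such that $dP_x(v)$ is the orthogonal
projection of $Q(v_1)-Q(v_2)$ on $\ker t$. Then:
$$
|P(x+rv_1)-P(x+rv_2+r^2v)|=r^2|q(v_1)-q(v_2)|+O(r^3).
$$
Since $t'P'(x'+\xi)=t'P'(x')+t'Q'(\xi)$ for all $\xi$, we obtain in the limit:
$$
|q'(h_*(v_1))-q'(h_*(v_2))|\le C|q(v_1)-q(v_2)|.
$$
By symmetry, $h_*$ matches $q$ with $q'$. By (1), it maps the critical set
of $q$ onto that of $q'$. These sets are the radicals of the two forms.
\end{proof}

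\section{The first unimodal strata}\label{SecStrata}

In this section, we introduce the singularities which obstruct stability.
From now on we assume that $m\ge\sigma$, and we put $p=n+1$. Note that $p\ge7$.

Let $f:(\R^m,0)\to(\R^n,0)$ be a smooth germ, and let $V$ and $W$ be the
kernel and the cokernel of $df_0$. In suitable coordinates we have:
\begin{equation}\label{Form}
f:V\times U\to W\times U,\qquad f(x,u)=(\phi(x,u),u),
\end{equation}
with $\phi(0,u)=0$ and $d\phi_0=0$. The germ $\phi(\cdot,0)$ is the
\emph{genotype} of $f$. We denote its quadratic part by $Q$, and we also
regard $Q$ as a linear map $S^2V\to W$.

\begin{defn}\label{DefSigma}
Let $\Sigma\subset J^p(m,n)$ be the set of jets whose genotype has the
following form, and define the \textbf{modulus} $\lambda:\Sigma\to\R$ as indicated.
\begin{enumerate}
\item[(a)] $s=-1$. Here $\dim V=2$, $\dim W=1$, and the genotype is
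$c(x)+O(|x|^5)$, where $c$ is a quartic with four distinct real linear
factors. The modulus is the $j$-invariant of $c$.
\item[(b)] $s\le-3$. Here $\dim W=1$ and, in suitable coordinates
$(x,w)\in\R^3\times\R^{-s-2}$, the genotype is $\pm|w|^2+c(x)+O(|x|^4)$, where
$c$ defines a smooth complex cubic curve. The modulus is the $j$-invariant
of this curve.
\item[(c)] $s=-2$. Here $\dim V=4$, $\dim W=2$ and, in suitable coordinates,
$Q(x)=(\sum x_i^2,\sum\mu_ix_i^2)$ with $\mu_1<\mu_2<\mu_3<\mu_4$. The modulus
is the $j$-invariant of the four points $\mu_i$.
\item[(d)] $0\le s\le3$. Here $\dim V=3$ and $W_0=Q(S^2V)$ has dimension $3$.
The map $Q:V\to W_0$ has no nonzero complex zero, and its Jacobian
determinant defines a smooth complex cubic curve $E$. The modulus is $j(E)$.
\item[(e)] $s\ge4$. Here $\dim V=4$ and $\mathcal P=\ker(Q:S^2V\to W)$ has
dimension $2$. The determinant restricts to a quartic on $\mathcal P$ with
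distinct complex roots. The modulus is the $j$-invariant of this quartic.
\end{enumerate}
\end{defn}

In each case $\Sigma$ is a semialgebraic submanifold, invariant under
contact equivalence. Its codimension is respectively:
$$
2+3+4,\qquad (1-s)+6,\qquad 8,\qquad 3(3+s)+3s,\qquad 4(4+s)+2(s-4),
$$
that is, $\sigma$. The function $\lambda$ is analytic and contact invariant.
It is given by a nonconstant rational function of $c$ or $Q$, so it is not
constant on any open subset of $\Sigma$.

\begin{defn}
A germ $f$ is \textbf{special} if $j^pf(0)\in\Sigma$ and $j^1f$ is transverse
at $0$ to the manifold of jets having the rank of $df_0$. In the form
\eqref{Form}, the second condition says that $(x,u)\mapsto d_x\phi(x,u)$
is a submersion to $\Hom(V,W)$ at $0$.
\end{defn}

\begin{exam}
For $m=n=9$, consider the germ which sends $(x,y,z,u)$ to:
$$
(x^2+2\mu yz+u_1y+u_2z,\ \ y^2+2\mu zx+u_3x+u_4z,\ \ z^2+2\mu xy+u_5x+u_6y,\ \ u).
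$$
It is special for all but finitely many $\mu$. The curve $E$ is
$(1+2\mu^3)xyz=\mu^2(x^3+y^3+z^3)$, and its $j$-invariant varies with $\mu$.
\end{exam}

\begin{thm}\label{Rigid}
Two Lipschitz equivalent special germs have the same modulus.
\end{thm}

The next two sections contain the proof. In both, $f$ and $f'$ are special
germs with $K\circ f=f'\circ H$, and a prime marks the objects attached to $f'$.

\section{Study of unfoldings of functions}\label{SecFunctions}

In this section, we treat cases (a) and (b). By the Morse lemma with
parameters, we can write:
$$
f(x,w,u)=(\phi(x,u)+|w|^2,u),\qquad x\in\R^l,\ w\in\R^e,
$$
where $\phi(0,u)=0$ and $\phi(x,0)=c(x)+O(|x|^{d+1})$. Here $(l,d,e)=(2,4,0)$
in case (a), and $(l,d,e)=(3,3,-s-2)$ in case (b). As $f$ is special, the map
$\ell(u)=d_x\phi(0,u)$ is a submersion at $0$. Let $X=\{w=0,\ u=0\}$, which we
identify with $\R^l$, and fix a blow-up $H_*=\lim H_j$ of $H$ at $0$. A zero of
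a function is called \emph{regular} if the differential does not vanish there.

\begin{thm}\label{ThmFunctions}
The map $H_*$ restricts to a linear isomorphism $h$ of $X$, and $c'\circ h$ is a
nonzero multiple of $c$. In particular $\lambda=\lambda'$.
\end{thm}
\begin{proof}
By Lemma \ref{Fibers} below, $H_*$ restricts to a homeomorphism $h$ of $X$.
Let us say that a tuple $\mathbf x=(x_0,\dots,x_l)$ is \emph{$c$-interpolable} if
$c+\alpha$ vanishes on it for some affine function $\alpha$.

An affinely independent tuple is $c$-interpolable by a unique
$\alpha_{\mathbf x}$, which is a rational function of $\mathbf x$. The regular zeros
of $c$ form a cone which spans $X$. So some independent tuple consists of
regular zeros of $c+\alpha_{\mathbf x}$, and therefore a dense set of tuples does.
For these tuples, Lemma \ref{Fibers} shows that $h(\mathbf x)$ is
$c'$-interpolable by a function $\alpha'$ with $|d\alpha'|\le C|d\alpha_{\mathbf x}|$.
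This bound allows us to pass to the limit. Thus $h(\mathbf x)$ is
$c'$-interpolable for \emph{every} independent tuple $\mathbf x$.

The restriction of $c'$ to a general affine hyperplane is not affine. So the
tuples which are not $c'$-interpolable are dense among the affinely dependent
tuples, and we have just seen that $h^{-1}$ sends them to dependent tuples. By
continuity, $h^{-1}$ sends every dependent tuple to a dependent tuple. Hence it
maps each hyperplane into a hyperplane, and onto it by invariance of domain.
It therefore maps lines to lines. Since $l\ge2$ and $h(0)=0$, the fundamental
theorem of affine geometry shows that $h$ is linear.

Finally we apply Lemma \ref{Fibers} with $\alpha=0$. Then $\alpha'$ is constant,
and it is zero because the regular zeros of $c$ accumulate at $0$. These zeros
are Zariski dense in $\{c=0\}$ and $c$ is reduced, so $c$ divides $c'\circ h$.
\end{proof}

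\begin{lem}\label{Fibers}
We have $H_*(X)=X$. Put $h=H_*|_X$. For every affine function $\alpha$ on $X$
there is an affine function $\alpha'$, with $|d\alpha'|\le C|d\alpha|$, such that
$c'+\alpha'$ vanishes at $h(x)$ for every regular zero $x$ of $c+\alpha$. The
constant $C$ does not depend on $\alpha$.
\end{lem}
\begin{proof}
Write $H(rx,0,0)=r(x',w',u')$. Since $f(rx,0,0)=O(r^3)$, the value of $f'$ at this
point is $O(r^3)$. This gives $u'=O(r^2)$, and then $|w'|^2=O(r)$. So
$H_*(X)\subset X$, and equality follows by symmetry.

Let $\eta_j=(y_j,u_j)$ be points of the target with $|\eta_j|=O(r^{d-1})$. We have
$\phi(x,u)=\phi(x,0)+\ell(u)x+O(|u||x|^2)$. So the rescaled fiber
$Z_j=r^{-1}f^{-1}(\eta_j)$ consists of the points $(x,w,u_j/r)$ such that:
\begin{equation}\label{Fiber}
r^{2-d}|w|^2+c(x)+\alpha_j(x)+\varepsilon_j(x)=0,\qquad
\alpha_j(x)=r^{1-d}\ell(u_j)x-r^{-d}y_j,
\end{equation}
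where $\varepsilon_j$ is continuous and is $O(r)$ on bounded sets.

We may assume that $c+\alpha$ has a regular zero $x$. As $\ell$ is a submersion,
we can choose $\eta_j$ with $\alpha_j=\alpha$, $|u_j|\le Cr^{d-1}|d\alpha|$ and
$y_j=O(r^d)$. Then $\eta'_j=K(\eta_j)$ satisfies
$|\eta_j'|\le Cr^{d-1}(|d\alpha|+o(1))$. So $Z_j'=H_j(Z_j)$ is described by the
analogue of \eqref{Fiber}, with $\limsup|d\alpha'_j|\le C|d\alpha|$ and
$\alpha'_j(0)=O(r^{-1})$. We pass to a subsequence, independent of $x$, along which
$d\alpha_j'$ converges, $\alpha_j'(0)$ converges in $[-\infty,+\infty]$, and $Z_j$
converges in the sense of Kuratowski to a closed set $Z$. By \eqref{Fiber} we have
$Z\subset X$, and $Z_j'$ converges to $h(Z)$.

Suppose that $e=0$. The intermediate value theorem gives $x\in Z$. So $h(x)$ is a
limit of points of $Z'_j$. This forces $\alpha_j'$ to converge to an affine function
$\alpha'$, and $c'+\alpha'$ vanishes at $h(x)$.

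Suppose that $e>0$, so that $d=3$. Then \eqref{Fiber} gives:
$$
\{c+\alpha<0\}\subset Z\subset\{c+\alpha\le0\}.
$$
Hence $x$ is a boundary point of $Z$ in $X$, and $h(x)$ is a boundary point of
$h(Z)$. Since $h(Z)$ is not empty, $\alpha_j'(0)$ does not tend to $+\infty$. If it
tended to $-\infty$, the equation of $Z_j'$ would have a solution $w'$ for every
$x'$, with $|w'|^2=O(1)$. As $h(Z)\subset X$, we would get $h(Z)=X$, which has no
boundary point. So $\alpha_j'$ converges to an affine function $\alpha'$, and:
$$
\{c'+\alpha'<0\}\subset h(Z)\subset\{c'+\alpha'\le0\}.
$$
The function $c'+\alpha'$ therefore vanishes on the boundary of $h(Z)$.
\end{proof}

\section{Study of unfoldings of quadratic maps}\label{SecQuadratic}

In this section, we treat cases (c), (d) and (e). Let $B$ be the symmetric
bilinear map with $B(x,x)=Q(x)$. The quadratic part of the function $\phi$ in
\eqref{Form} is:
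$$
\Phi(x,u)=\Phi_u(x)=Q(x)+L(u)x,
$$
where $L:U\to\Hom(V,W)$ is linear. Since $f$ is special, the linear map:
\begin{equation}\label{Onto}
A:V\times U\to\Hom(V,W),\qquad A(w,u)=d(\Phi_u)_w=L(u)+2B(w,\cdot),
\end{equation}
is onto. We call $\Phi$ a \textbf{model} whenever this holds. An
\textbf{equivalence of models} is a bi-Lipschitz homeomorphism
$G(x,u)=(h_u(x),k(u))$ of $V\times U$, with $G(0)=0$ and $k$ a bi-Lipschitz
homeomorphism of $U$, such that $h_u$ matches $\Phi_u$ with $\Phi'_{k(u)}$ with a
constant independent of $u$.

\begin{lem}
Every blow-up $G$ of $H$ at $0$ is an equivalence between the models of $f$ and $f'$.
\end{lem}
\begin{proof}
We have $K_*\circ df_0=df'_0\circ G$ and $df_0(x,u)=(0,u)$. So $G$ has the required
form, and so does $G^{-1}$. On bounded sets, $\phi(r\zeta)=r^2\Phi(\zeta)+O(r^3)$.
For $z_i=r(x_i,u)$ we have:
$$
|\phi'(H(z_1))-\phi'(H(z_2))|\le C|f(z_1)-f(z_2)|
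=Cr^2|\Phi_u(x_1)-\Phi_u(x_2)|+O(r^3).
$$
Dividing by $r^2$ gives one of the two matching inequalities in the limit. The
other follows by symmetry.
\end{proof}

We will use the set of double points:
$$
D_u=\{(x_1,x_2):x_1\ne x_2,\ \Phi_u(x_1)=\Phi_u(x_2)\}.
$$
It is semialgebraic, and $h_u\times h_u$ maps it homeomorphically onto $D'_{k(u)}$.
Writing $(x_1,x_2)=(w+z,w-z)$, we get:
\begin{equation}\label{Double}
D_u=\{(w,z):z\ne0,\ A(w,u)z=0\}.
\end{equation}

A \emph{critical pair} consists of nonzero $x\in V$ and $t\in W^*$ with
$t\circ B(x,\cdot)=0$. It defines a linear form on $U$:
$$
\omega_{x,t}(u)=t(L(u)x).
$$
This form is nonzero, because $t(A(w,u)x)=\omega_{x,t}(u)$ and $A$ is onto. We say
that $(x,t)$ is a \emph{fold pair} if moreover $B(x,V)=\ker t$ and $t\circ Q$ does
not vanish identically on $\ker B(x,\cdot)$.

\begin{lem}\label{Web}
Let $G$ be an equivalence of models and let $k_*$ be a blow-up of $k$ at $0$. For
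every fold pair $(x,t)$ of $\Phi$, there are a critical pair $(x',t')$ of $\Phi'$ and
a number $b\neq0$ such that:
$$
\omega'_{x',t'}\circ k_*=b\,\omega_{x,t}.
$$
\end{lem}
\begin{proof}
For $\zeta_i=(x_i,u_i)$ in a bounded neighborhood of the two points $(\pm x,0)$,
comparison with $(x_2,u_1)$ gives:
$$
|\Phi'(G(\zeta_1))-\Phi'(G(\zeta_2))|\le C\bigl(|\Phi(\zeta_1)-\Phi(\zeta_2)|+|u_1-u_2|\bigr).
$$
By McShane's extension theorem, there is a Lipschitz map $\kappa:W\times U\to W$ with
$\kappa(\Phi(\xi,u),u)=\Phi'(G(\xi,u))$ on this neighborhood. We refine the sequence
defining $k_*$ so that $\kappa$ has a blow-up $\kappa_*$ at $(Q(x),0)$ and $h_0$ has
blow-ups at $\pm x$.

Put $x'_\pm=h_0(\pm x)$. Blowing up the identity $\kappa(Q(\xi),0)=Q'(h_0(\xi))$ at
$\pm x$, we find that $B'(x'_+,V)$ and $B'(x'_-,V)$ are both equal to
$\kappa_*(\ker t\times0)$. By Lemma \ref{Rank}, this space is a hyperplane $\ker t'$.
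So $x'=x'_+-x'_-$ and $t'$ form a critical pair. Put $\omega=\omega_{x,t}$ and
$\omega'_\pm(u)=t'(L'(u)x'_\pm)$. The differential of $t'\circ\Phi'$ at $(x'_\pm,0)$
is $(v,u)\mapsto\omega'_\pm(u)$.

After changing the sign of $t$, we may assume that $t\circ Q$ takes positive values
on $\ker B(x,\cdot)$. We claim that there are functions $\beta_\pm$ on $(0,\infty)$
such that:
\begin{equation}\label{Leaves}
t'\kappa_*(y,u)-\omega'_\pm(k_*(u))=\beta_\pm(t(y)\mp\omega(u))
\quad\text{ whenever } t(y)\mp\omega(u)>0.
\end{equation}
It suffices to treat the upper sign. Fix $\theta>0$ and $v_0\in\ker B(x,\cdot)$ with
$tQ(v_0)=\theta$. If $t(y)-\omega(u)=\theta$, we can solve
$2B(x,v)=y-L(u)x-Q(v_0)$ for $v$. The point $\zeta=(x+\sqrt r\,v_0+rv,ru)$ then
satisfies:
$$
\Phi(\zeta)=Q(x)+ry+O(r^{3/2}),\qquad
\Phi'(G(\zeta))=Q'(x'_+)+r\kappa_*(y,u)+o(r).
$$
A second pair $(\tilde y,\tilde u)$ with the same $\theta$ gives a point $\tilde\zeta$
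with the same $v_0$. So $|\zeta-\tilde\zeta|=O(r)$. The points $G(\zeta)$ and
$G(\tilde\zeta)$ are thus at distance $O(r)$ and tend to $(x'_+,0)$. By the mean value
theorem:
$$
t'\Phi'(G(\zeta))-t'\Phi'(G(\tilde\zeta))=\omega'_+\bigl(k(ru)-k(r\tilde u)\bigr)+o(r).
$$
Dividing by $r$ proves the claim.

Subtracting the two identities \eqref{Leaves}, we obtain for all $\eta>|\omega(u)|$:
$$
\omega'_{x',t'}(k_*(u))=\beta_-(\eta+\omega(u))-\beta_+(\eta-\omega(u)).
$$
The left-hand side does not depend on $\eta$. Hence, for all positive $\theta_1$,
$\theta_2$ and $\delta$:
$$
\beta_-(\theta_1+\delta)-\beta_-(\theta_1)=\beta_+(\theta_2+\delta)-\beta_+(\theta_2).
$$
The continuous functions $\beta_\pm$ are therefore affine with the same slope. As
$k_*(0)=0$, we get $\omega'_{x',t'}\circ k_*=b\,\omega$. Since $k_*$ is onto, $b\neq0$.
\end{proof}

\subsection{Case $n-m=-2$}

\begin{thm}
In case (c), equivalent models have the same modulus.
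\end{thm}
\begin{proof}
Up to scalars, the critical pairs are $(e_i,t_i)$, $1\le i\le4$, where $(e_i)$ is the
standard basis and $t_i=(-\mu_i,1)$. All of them are fold pairs. By \eqref{Onto}, the
associated forms $\omega_1,\dots,\omega_4$ are independent. By Lemma \ref{Web}, there
are a permutation $\pi$ and numbers $b_i\ne0$ with:
\begin{equation}\label{Diagonal}
\omega'_{\pi(i)}\circ k_*=b_i\omega_i.
\end{equation}

Up to translations of the source and the target, we have:
$$
\Phi_u(x)=\Bigl(\sum x_j^2,\ \sum(\mu_jx_j^2+\omega_jx_j)\Bigr),\qquad \omega_j=\omega_j(u).
$$
We look for the points where $\Phi_u$ has rank $0$, or has rank $1$ and a Hessian of
nullity at least $2$. At $x=0$ the rank is $0$ if $\omega=0$, and otherwise the
Hessian is definite. At a critical point $x\ne0$ the rank is $1$, the kernel is
$x^\perp$, and there is $\tau$ with $2(\mu_j-\tau)x_j+\omega_j=0$ for all $j$. The
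Hessian is the restriction of $\sum(\mu_j-\tau)v_j^2$ to $x^\perp$. Its nullity is
at least $2$ exactly when, for some $i$:
$$
\tau=\mu_i,\qquad x_i=0,\qquad \sum_{j\ne i}\frac{x_j^2}{\mu_j-\mu_i}=0.
$$
Thus such a point exists if and only if $\omega(u)$ belongs to one of the cones:
$$
\mathcal C_i=\Bigl\{\omega\in\R^4:\ \omega_i=0,\ \
\sum_{j\ne i}\frac{\omega_j^2}{(\mu_j-\mu_i)^3}=0\Bigr\}.
$$
By Lemma \ref{Rank}, this condition on $u$ is carried by $k$ to the same condition for
$\Phi'$. As it defines a closed cone in $U$, the same is true for $k_*$.

We have $\mathcal C_1=\mathcal C_4=\{0\}$, while $\mathcal C_2$ and $\mathcal C_3$ are
the zero sets of nondegenerate indefinite ternary forms. Each of the latter is Zariski
dense in an irreducible quadric and spans its coordinate hyperplane. The linear map
given by \eqref{Diagonal} sends $\mathcal C_2\cup\mathcal C_3$ onto
$\mathcal C'_2\cup\mathcal C'_3$. So $\pi$ preserves $\{2,3\}$, and there are numbers
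$\nu_2,\nu_3$ such that:
$$
(\mu'_{\pi(j)}-\mu'_{\pi(i)})^3=\nu_i\,b_j^2\,(\mu_j-\mu_i)^3\qquad(i=2,3,\ j=1,4).
$$
It follows that the real cross-ratio
$\frac{(\mu_1-\mu_2)(\mu_4-\mu_3)}{(\mu_1-\mu_3)(\mu_4-\mu_2)}$ does not change when each
$\mu_i$ is replaced by $\mu'_{\pi(i)}$. Hence $\lambda=\lambda'$.
\end{proof}

\subsection{Case $0\le n-m\le3$}

\begin{thm}
In case (d), equivalent models have the same modulus.
\end{thm}
\begin{proof}
Since $E$ is smooth, $B(z,\cdot):V\to W_0$ has rank $2$ for $[z]\in E$, and rank $3$
for $[z]\notin E$. Put $U_0=\{u:L(u)V\subset W_0\}$. If $u\in U_0$, then
\eqref{Double} shows that $\dim D_u=3$. If $u\notin U_0$, the vector $z$ in
\eqref{Double} is confined to a proper subspace of $V$. This subspace contains only
finitely many directions of $E$, so $\dim D_u\le2$. Hence $k(U_0)=U_0'$. The
restriction of $\Phi$ to $V\times U_0$ is a model with values in $W_0$, and $G$
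restricts to an equivalence. We may therefore assume that $W=W_0$.

Each $[x]\in E$ determines a unique $[t]$ such that $(x,t)$ is a complex critical pair.
The map $[x]\mapsto[x\otimes t]$ embeds $E$ in the projective space of those linear
forms on $\Hom(V,W)$ which vanish on all $B(w,\cdot)$. By \eqref{Onto}, composition
with $L$ is injective on these forms. So we obtain an embedding:
$$
\iota:E\to\PP(U^*\otimes\mathbb C),\qquad [x]\mapsto[\omega_{x,t}].
$$

Let $v$ span $\ker B(x,\cdot)$. The derivative of the Jacobian determinant at $x$ in the
direction $v$ is a nonzero multiple of $tQ(v)$. The complexification of $Q$ is finite, so
its restriction to the cone over $E$ is an immersion at a general point. At such a point
$v$ is not tangent to the cone, that is, $tQ(v)\ne0$. Thus all but finitely many real
points of $E$ give fold pairs.

By Rademacher's theorem, $k_*$ is differentiable at some point. Its differential $T$ there
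is invertible, because $k_*$ is bi-Lipschitz. Lemma \ref{Web} gives
$\omega'_{x',t'}\circ T=b\,\omega_{x,t}$ for every fold pair. A real cubic has infinitely
many real points, so the irreducible curves $T^*(\iota'(E'))$ and $\iota(E)$ have
infinitely many points in common. They are equal, and $E\cong E'$.
\end{proof}

\subsection{Case $n-m\ge4$}

Here $Q$ has no critical pair giving a fold, and we use multiple points instead.

\begin{thm}
In case (e), if two models are equivalent, then a linear automorphism of $V$ carries
$\mathcal P$ to $\mathcal P'$. In particular $\lambda=\lambda'$.
\end{thm}
\begin{proof}
By Lemma \ref{Directions} below, there is a bijection $\tau$ of $\PP(V)$ such that:
\begin{equation}\label{Dir}
[h_u(x_1)-h_u(x_2)]=\tau[x_1-x_2]\qquad\text{for all $u$ and all }(x_1,x_2)\in D_u.
\end{equation}
We also have $\Phi_u(w+a)=\Phi_u(w)+A(w,u)a+Q(a)$, and $A$ is onto. Hence, if $Q$
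coincides with an affine map on a set, then a translate of this set lies in a fiber
of some $\Phi_u$.

This applies to the vertices of any triangle. Three distinct collinear points of $\PP(V)$
are the directions of the sides of a triangle. So \eqref{Dir} shows that $\tau$ preserves
collinearity, and the same holds for $\tau^{-1}$. By the fundamental theorem of real
projective geometry, $\tau$ is induced by a linear automorphism $T$ of $V$.

Let $q\in\mathcal P$ have rank $4$. The tensor $q+e_0e_\infty$ is nondegenerate on
$\R e_0\oplus V\oplus\R e_\infty$, so it equals $\sum_{j=1}^6\pm f_j^2$ for some basis
$(f_j)$. The identity component of its orthogonal group acts irreducibly. After applying a
general element of this group, we may thus assume that every $f_j$ has a nonzero
$e_0$-coordinate. Reducing modulo $e_\infty$, we get $q=\sum\gamma_j(e_0+a_j)^2$, with
$\gamma_j\ne0$ and with points $a_j$ which span $V$ affinely. In other words:
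\begin{equation}\label{Moments}
\sum\gamma_j=0,\qquad\sum\gamma_ja_j=0,\qquad\sum\gamma_ja_j^2=q.
\end{equation}
Up to a scalar, $(\gamma_j)$ is the only affine relation between these six points, and
$\sum\gamma_jQ(a_j)=Q(q)=0$. So $Q$ coincides with an affine map on the $a_j$, and the
points $w+a_j$ lie in a fiber of $\Phi_u$ for some $(w,u)$.

The points $a_j'=h_u(w+a_j)$ lie in a fiber of $\Phi'_{k(u)}$. By \eqref{Dir}, each
$a_i'-a_j'$ is a multiple of $T(a_i-a_j)$. The three factors are equal for every
nondegenerate triangle, and the $a_j$ are not collinear. So $a_j'=\beta\,Ta_j+v$ with
$\beta\ne0$ and $v$ independent of $j$. Using \eqref{Moments}, we find:
$$
0=\sum\gamma_j\Phi'_{k(u)}(a'_j)=\beta^2\,Q'\bigl((S^2T)q\bigr).
$$
The elements of rank $4$ span $\mathcal P$, so $(S^2T)\mathcal P=\mathcal P'$.
\end{proof}

\begin{lem}\label{Directions}
There is a bijection $\tau$ of $\PP(V)$ satisfying \eqref{Dir}.
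\end{lem}
\begin{proof}
A nonzero element of $\mathcal P$ of rank at most $2$ would be a multiple root of the
determinant. So $B(w,z)\ne0$ when $w$ and $z$ are nonzero. Put:
$$
\Gamma(u)=\{[z]\in\PP(V):L(u)z\in B(V,z)\}.
$$
For $[z]\in\Gamma(u)$ there is a unique $w$ with $A(w,u)z=0$. By \eqref{Double}, the
semialgebraic set $\Gamma(u)$ is finite if and only if $\dim D_u\le1$. Hence $\Gamma(u)$ is
finite if and only if $\Gamma'(k(u))$ is.

Fix $z\ne0$ and consider the vector space $S_z=\{(w,u):A(w,u)z=0\}$. If $[\tilde z]\ne[z]$,
the map $(w,u)\mapsto A(w,u)\tilde z$ sends $S_z$ onto $W$. So the condition
$[\tilde z]\in\Gamma(u)$ has codimension $\dim W-4=s\ge4$ in $S_z$. Since $\dim\PP(V)=3$, we
have $\Gamma(u)=\{[z]\}$ for all $(w,u)$ in a dense subset of $S_z$.

For such $(w,u)$ and for $\rho>0$, put $z'(\rho)=h_u(w+\rho z)-h_u(w-\rho z)$. Its direction
belongs to the finite set $\Gamma'(k(u))$, so it does not depend on $\rho$. As $G$ is
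bi-Lipschitz, $|z'(\rho)|\ge\rho|z|/C$, and $z'(\rho)$ stays at a bounded distance from
$h_0(\rho z)-h_0(-\rho z)$. Therefore:
$$
[z'(1)]=\lim_{\rho\to\infty}[h_0(\rho z)-h_0(-\rho z)].
$$
The right-hand side depends only on $[z]$, and we call it $\tau[z]$. By continuity, the
equality $[z'(1)]=\tau[z]$ holds on the whole of $S_z$, which is \eqref{Dir}. The same
construction applied to $G^{-1}$ gives the inverse of $\tau$.
\end{proof}

This completes the proof of Theorem \ref{Rigid}.

\section{Applications to the density of stable maps}\label{SecDensity}

In this section, we pass from germs to maps. We keep the assumption $m\ge\sigma$, and we use
two results of J.~Mather.
\begin{itemize}
\item There is a closed, contact invariant, semialgebraic set $\Pi\subset J^p(m,n)$, of
codimension at least $\sigma$, whose complement is a finite union of contact orbits
\cite{M5,M6}.
\item A germ whose $p$-jet extension is transverse to its contact orbit is stable
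\cite{M5}. Two stable germs with contact equivalent $p$-jets are $C^\infty$ right-left
equivalent \cite{M4}.
\end{itemize}
We use the same letters $\Sigma$ and $\Pi$ for the corresponding subsets of $J^p(M,N)$, and
we put $\Sigma(g)=(j^pg)^{-1}(\Sigma)$.

\begin{thm}\label{Main}
Let $M$ and $N$ be nonempty manifolds whose dimensions $(m,n)$ are not nice. Then every
homotopy class of maps $M\to N$ contains a nonempty open set $\mathcal U$ in which no map is
Lipschitz stable.
\end{thm}
\begin{proof}
We take the open set $\mathcal U$, the compact set $\Delta$ and the function $\nu$ given by
Lemma \ref{Open} below.

The germs whose jet lies outside $\Pi$, and whose jet extension is transverse to the contact
orbit, form finitely many $C^\infty$ classes. Let us call them \emph{ordinary}. By Theorem
\ref{Rigid}, the moduli of the special germs which are Lipschitz equivalent to an ordinary
germ form a finite set $\Lambda_0$.

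For any map $g$, let $X(g)$ be the set of points of $M$ where the germ of $g$ is Lipschitz
equivalent to a special germ with modulus outside $\Lambda_0$. By Theorem \ref{Rigid} again,
this modulus defines a function $\lambda_g:X(g)\to\R$. Let $\Lambda(g)$ be the set of values
of $\lambda_g$ at its local maxima, strict or not. Each such value is the supremum of
$\lambda_g$ on a member of a countable basis of $M$, so $\Lambda(g)$ is countable. Lipschitz
equivalent maps have the same set $\Lambda(g)$.

Suppose that $f\in\mathcal U$ is Lipschitz stable. Let $\mathcal V\subset\mathcal U$ be an open
neighborhood of $f$ made of maps Lipschitz equivalent to $f$. By the Baire property of
$C^\infty(M,N)$ and Thom's transversality theorem, there is $g\in\mathcal V$ such that $j^pg$ is
transverse to all the orbits outside $\Pi$, and:
$$
\nu(g)\notin\Lambda_0\cup\Lambda(f).
$$
At the points of $\Delta\setminus\Sigma(g)$ the germ of $g$ is ordinary, so these points are not
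in $X(g)$. At the points of $\Delta\cap\Sigma(g)$ it is special. So an interior point of $\Delta$
at which $\nu(g)$ is attained belongs to $X(g)$ and is a local maximum of $\lambda_g$. This gives
$\nu(g)\in\Lambda(g)=\Lambda(f)$, a contradiction.
\end{proof}

\begin{lem}\label{Open}
In every homotopy class there is a nonempty open set $\mathcal U$, and there is a compact set
$\Delta\subset M$, such that the following hold for $g\in\mathcal U$.
\begin{enumerate}
\item The set $\Delta\cap\Sigma(g)$ is a closed disk of dimension $m-\sigma$, and the germ of $g$
is special at each of its points. At the other points of $\Delta$, $j^pg$ lies outside $\Pi$.
\item The maximum $\nu(g)$ of $\lambda\circ j^pg$ on this disk is attained in the interior of
$\Delta$. If $m>\sigma$, then $\lambda\circ j^pg$ is not constant on the disk.
\item The level sets of $\nu:\mathcal U\to\R$ are closed and nowhere dense.
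\end{enumerate}
\end{lem}
\begin{proof}
The intersection of $\Sigma$ with the closure of $\Pi\setminus\Sigma$ lies in the frontier of
the semialgebraic set $\Pi\setminus\Sigma$. So its dimension is less than that of $\Sigma$. We can
therefore choose a contact invariant open set $O$ of jets which meets $\Sigma$, such that
$\Sigma\cap O$ is closed in $O$, $\Pi\cap O\subset\Sigma$, and $d\lambda\ne0$ on $\Sigma\cap O$.
Take an arc of jets in $\Sigma\cap O$ with modulus $\lambda_0+t$, and let $f_t:V\to W$ be the
corresponding polynomial genotypes.

The jets of genotypes described in Definition \ref{DefSigma} form a submanifold $\Sigma_0$ of
codimension $\sigma$ in $J^p(V,W)$. The partial derivatives of $f_0$ are independent in its normal
space. In cases (c), (d) and (e), this holds because their linear parts are independent. In cases
(a) and (b), it holds because the $w_i$ and the partial derivatives of $c$ are independent. We
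complete them to a basis of the normal space by polynomial maps $\psi_1,\dots,\psi_{\sigma-\dim V}$
vanishing at $0$. For $v\in\R^{m-\sigma}$, put:
$$
g_0(x,u,v)=\Bigl(f_{-|v|^2}(x)+\sum u_i\psi_i(x),\ u,\ v\Bigr).
$$
The jet extension of an unfolding meets $\Sigma$, and does so transversally, exactly when the
relative jet extension has the same property for $\Sigma_0$. So near $0$ the map $j^pg_0$ is
transverse to $\Sigma$, we have $\Sigma(g_0)=\{x=0,\ u=0\}$, and the modulus on this set is
$\lambda_0-|v|^2$.

We deform a map in the given homotopy class on a ball so that it contains this germ, and we still
call the result $g_0$. Put $\Delta=\{|(x,u)|\le\delta,\ |v|\le\delta\}$ with $\delta$ small. If $g$
is close to $g_0$, then $j^pg(\Delta)\subset O$ and $j^pg$ is transverse to $\Sigma$ on $\Delta$.
By the implicit function theorem, $\Delta\cap\Sigma(g)$ is the graph of a small function of $v$
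depending continuously on $g$. Transversality to $\Sigma$ implies transversality to the rank
stratum containing it. This gives (1), (2) and the continuity of $\nu$. Finally, as $d\lambda\ne0$,
an arbitrarily small perturbation of $g$ near a maximum point moves the jet there, inside $\Sigma$,
to a larger modulus. This increases $\nu$ and proves (3).
\end{proof}

\begin{cor}\label{Dense}
Let $M$ and $N$ be nonempty manifolds of arbitrary dimensions $m$ and $n$, with $M$ compact. The
Lipschitz stable maps are dense in $C^\infty(M,N)$ if and only if $(m,n)$ is a pair of nice
dimensions.
\end{cor}
\begin{proof}
In the nice dimensions the $C^\infty$ stable maps are dense \cite{M5,M6}, and they are Lipschitz
stable. In the other dimensions, apply Theorem \ref{Main}.
\end{proof}

\begin{cor}\label{Types}
If $m>\sigma$, there is a nonempty open set of maps $M\to N$ each of which has uncountably many
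singular germs that are pairwise Lipschitz inequivalent.
\end{cor}
\begin{proof}
For $g\in\mathcal U$, the modulus takes an interval of values on the disk of Lemma \ref{Open}.
Apply Theorem \ref{Rigid}.
\end{proof}

\begin{rem}
The map $g_0$ differs from the given map only on a ball. So, for noncompact $M$, Lipschitz stable
maps also fail to be dense among proper maps outside the nice dimensions, provided that proper maps
exist.
\end{rem}

\begin{rem}
There is no conflict with the triviality results of \cite{RT}. A contact equivalence has to respect
only the fiber over the origin. Our proofs use the nearby fibers of the unfolding, and it is their
relative position which determines the modulus. We do not know whether every proper Lipschitz stable
map is $C^\infty$ stable.
\end{rem}

\begin{thebibliography}{99}
\bibitem{Du} J.-P.~Dufour, Sur la stabilit\'e des diagrammes d'applications diff\'erentiables,
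Ann. Sci. \'Ecole Norm. Sup. 10 (1977), 153--174.
\bibitem{dPW} A.~du~Plessis and C.~T.~C.~Wall, On $C^1$-stability and
$\mathcal A^{(1)}$-determinacy, Publ. Math. IH\'ES 70 (1989), 5--46.
\bibitem{DF} N.~Dutertre and T.~Fukui, On the topology of stable maps,
J. Math. Soc. Japan 66 (2014), 161--203.
\bibitem{GWPL} C.~G.~Gibson, K.~Wirthm\"uller, A.~du~Plessis and E.~Looijenga,
Topological stability of smooth mappings, Lecture Notes in Math. 552, Springer, 1976.
\bibitem{HP} J.-P.~Henry and A.~Parusi\'nski, Existence of moduli for bi-Lipschitz equivalence
of analytic functions, Compositio Math. 136 (2003), 217--235.
\bibitem{M4} J.~Mather, Stability of $C^\infty$ mappings IV: Classification of stable germs by
$\R$-algebras, Publ. Math. IH\'ES 37 (1969), 223--248.
\bibitem{M5} J.~Mather, Stability of $C^\infty$ mappings V: Transversality,
Adv. Math. 4 (1970), 301--336.
\bibitem{M6} J.~Mather, Stability of $C^\infty$ mappings VI: The nice dimensions,
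Lecture Notes in Math. 192, Springer, 1971, 207--253.
\bibitem{Mo} T.~Mostowski, Lipschitz equisingularity, Dissertationes Math. 243 (1985).
\bibitem{NRT} N.~Nguyen, M.~A.~S.~Ruas and S.~Trivedi, Classification of Lipschitz simple
function germs, Proc. London Math. Soc. 121 (2020), 51--82.
\bibitem{Pa} A.~Parusi\'nski, Lipschitz stratification of subanalytic sets,
Ann. Sci. \'Ecole Norm. Sup. 27 (1994), 661--696.
\bibitem{Ru} M.~A.~S.~Ruas, Old and new results on density of stable mappings, in
Handbook of Geometry and Topology of Singularities III, Springer, 2022.
\bibitem{RT} M.~A.~S.~Ruas and S.~Trivedi, Bi-Lipschitz geometry of contact orbits in the
boundary of the nice dimensions, Asian J. Math. 23 (2019), 953--968.
\bibitem{RV} M.~A.~S.~Ruas and G.~Valette, $C^0$ and bi-Lipschitz $\mathcal K$-equivalence of
mappings, Math. Z. 269 (2011), 293--308.
\bibitem{Sa} J.~E.~Sampaio, Bi-Lipschitz homeomorphic subanalytic sets have bi-Lipschitz
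homeomorphic tangent cones, Selecta Math. 22 (2016), 553--559.
\bibitem{Wh} H.~Whitney, On singularities of mappings of Euclidean spaces I,
Ann. of Math. 62 (1955), 374--410.
\end{thebibliography}

\end{document}
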